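\documentclass[12pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\setlist[enumerate]{label={\upshape(\roman*)}}

\title{On the typical structure of Sidon sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Saxton and Thomason constructed $5^{(1/2+o(1))\sqrt n}$ Sidon subsets of $[n]$ by lifting a modular Sidon set, and Yang recently proved a matching upper bound. We show that lifting accounts for almost all Sidon sets. A typical Sidon set in $[n]$ has $(2/5+o(1))\sqrt n$ elements. All but $o(\sqrt n)$ of them form a lift of an asymptotically extremal Sidon set modulo some $m\sim n/4$, or of a symmetric analogue modulo some $m\sim n/2$. We prove a similar result, with a modulus of order $t^2$, for Sidon sets of any size $t$ with $n^{1/3+\beta}\le t=o(\sqrt n)$, and we show that there are $((\gamma+o(1))n/t^2)^t$ such sets, where $\gamma=1.196\ldots$\,. The results extend to sets that have polynomially fewer Sidon 4-tuples than a random set of the same size.
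\end{abstract}

\section{Introduction}\label{intro}
A \textit{Sidon 4-tuple} in an abelian group is an ordered tuple $(a,b,c,d)$ such that $a+b=c+d$ and $\{a,b\}\cap\{c,d\}=\emptyset$. Following Balogh and Li \cite{BL}, we call a set containing at most $\alpha$ such tuples an \textit{$\alpha$-generalized Sidon set}. When $\alpha=0$ it is a \textit{Sidon set}. The largest Sidon set in $[n]$ has $(1+o(1))\sqrt n$ elements \cite{ET,Si}, and Cameron and Erd\H os \cite{CE} asked how many Sidon sets $[n]$ contains. Kohayakawa, Lee, R\"odl and Samotij \cite{KLRS} and Saxton and Thomason \cite{ST,ST2} showed that the answer is $2^{\Theta(\sqrt n)}$. Balogh and Li extended this to $\alpha=O(n/\log^5n)$. Recently, Yang \cite{Y} proved that there are $5^{(1/2+o(1))\sqrt n}$ Sidon sets in $[n]$.

The lower bound in this formula is due to Saxton and Thomason. Take a Sidon set $S\subseteq\Z_m$ with $m\sim n/4$ and $|S|\sim\sqrt m$, and either omit each residue of $S$ or choose one of its four representatives in $[4m]$. The sets obtained in this way are very special, since they come from almost perfect difference sets.

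We ask what a \emph{typical} Sidon set looks like. For sum-free sets, the corresponding question was answered by Green \cite{G} and Sapozhenko \cite{Sa}, and for a prescribed size by Alon, Balogh, Morris and Samotij \cite{ABMS}. Those results rest on a description of the large sum-free sets. No such description is known for Sidon sets (see \cite{EM}), and to our knowledge their typical structure has not been determined. We show that a typical Sidon set nevertheless has a modulus, modulo which it lies in an almost perfect configuration.

A \textit{pattern of type $1$} is a set $S\subseteq\Z_m$, and its \textit{cells} are its one-element subsets. A \textit{pattern of type $2$} is a set $S\subseteq\Z_m$, together with a residue $\sigma$, such that $S$ is a union of two-element \textit{cells} $\{a,\sigma-a\}$. A \textit{defect} is a Sidon 4-tuple in $S$ that does not contain two different elements of one cell. A \textit{lift} of the pattern is a set of integers whose residues lie in $S$, with no two of the integers in the same cell.

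Thus a pattern of type 1 without defects is a Sidon set in $\Z_m$. Patterns of type 2 without defects are close relatives of the symmetric Sidon sets of \cite{FFK}. Counting differences shows that a pattern of type $\iota$ with $o(m)$ defects has at most $(1+o(1))\sqrt{\iota m}$ elements. Our first result is the following. Here and in Theorem~\ref{sparse}, $K$ is an absolute constant.

\begin{thm}\label{dense}
Let $\beta,\eps>0$ and $0\le\alpha=\alpha(n)\le n^{1-\beta}$. There is $c>0$ such that, for large $n$, all but an $e^{-c\sqrt n}$ proportion of the $\alpha$-generalized Sidon sets $A\subseteq[n]$ have the following properties. We have $|A|=(2/5\pm\eps)\sqrt n$. After at most $\eps\sqrt n$ elements are deleted, $A$ is a lift of a pattern $S\subseteq\Z_m$ of type $\iota\in\{1,2\}$ with
\[
m=(1\pm\eps)\frac{\iota n}4,\qquad |S|=(1\pm\eps)\sqrt{\iota m},
\]
and with at most $K\alpha$ defects.
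\end{thm}

For Sidon sets the pattern has no defects. A set that is Sidon modulo $m$ is also Sidon modulo $2m$, so both types lead to the same consequence.

\begin{cor}
Almost every Sidon set in $[n]$ becomes a Sidon set modulo some integer $m=(1/2+o(1))n$ after $o(\sqrt n)$ of its elements are deleted.
\end{cor}

Our second result shows that the same phenomenon occurs far below the extremal size. Let $\xi=3.921\ldots$ be the positive root of $(1+\xi)\ln(1+\xi)=2\xi$, and let $\gamma=e^2\xi/(1+\xi)^2=1.196\ldots$\,.

\begin{thm}\label{sparse}
Let $\beta,\eps>0$. Suppose that $t=t(n)$ and $\alpha=\alpha(n)$ satisfy $n^{1/3+\beta}\le t=o(\sqrt n)$ and $0\le\alpha\le t^4/n^{1+\beta}$.
\begin{enumerate}
\item The number of $\alpha$-generalized Sidon sets of size $t$ in $[n]$ is $\big((\gamma+o(1))n/t^2\big)^t$.
\item There is $c>0$ such that, for large $n$, all but an $e^{-ct}$ proportion of them become, after at most $\eps t$ elements are deleted, a lift of a pattern $S\subseteq\Z_m$ of type $\iota\in\{1,2\}$ with
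\[
m=(1\pm\eps)\,\iota\,(1+1/\xi)^2t^2,\qquad |S|=(1\pm\eps)\sqrt{\iota m},
\]
and with at most $(\eps t+K\alpha)n/t^2=O(mn^{-\beta})$ defects.
\end{enumerate}
\end{thm}

For $\alpha=0$, the upper bound in (i) was known with $32e$ in place of $\gamma$ \cite{KLRS}. The lower bound on $t$ and the upper bound on $\alpha$ are best possible up to the factors $n^\beta$. Indeed, for $t=o(n^{1/3})$ a greedy count gives $\binom nte^{-o(t)}$ Sidon sets, and for $\alpha\gg t^4/n$ almost every $t$-set is an $\alpha$-generalized Sidon set.

The proofs begin with the container method \cite{BMS,ST}. Sections~\ref{cont} and \ref{count} follow the plan of Yang \cite{Y}, who sets aside the tuples with a popular sum or difference, cuts each container into parts that a Sidon set meets at most once, and applies a weighted Erd\H os--Tur\'an inequality. For sparse sets these parts have polynomial size, so we use a different partition, built on a random sample of the container.

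The main new step is in Section~\ref{struct}. In an extremal container a typical short difference has about $k$ representations, for a suitable $k$, and isometries of $\Z$ carry these representations to one another. Each isometry that is used often loses a fixed amount at the two ends of its domain, and the total loss is prescribed by the two ends of $[n]$. This leaves room for only $2k-1+o(k)$ such isometries. A theorem of Freiman type then places almost all of them in one cyclic or dihedral group, which supplies the modulus.

Section~\ref{tools} collects notation and tools. The theorems are proved in Section~\ref{proofs}, and Section~\ref{remarks} discusses what remains open. Logarithms are natural, $L=\log n$, and we ignore rounding where it is harmless.

\section{Notation and tools}\label{tools}
\subsection{Parameters and weights}
We prove both theorems together, and we may assume that $\beta\le1/6$. In the \textit{dense case} (Theorem~\ref{dense}), let $k=4$ and $\lambda=1$. In the \textit{sparse case} (Theorem~\ref{sparse}), let $k$ be a multiple of 4 nearest to $n/((1+1/\xi)^2t^2)$, so that $k\to\infty$, and let $\lambda=\xi/k$. Put
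\[
M=\sqrt{n/k},\qquad N=kM=\sqrt{kn},\qquad \Lambda=(1+k\lambda)^M.
\]
In both cases
\begin{equation}\label{par}
\lambda\le1,\qquad 3\le k\lambda\le4,\qquad k=O(Mn^{-\beta}),\qquad \alpha k=O(M^2n^{-\beta}).
\end{equation}
All objects depend on $n$, which tends to infinity along an arbitrary sequence. In the dense case, an integer that is $o(k^j)$ equals zero for large $n$. If an estimate holds for every fixed positive value of a parameter, then it also holds when that parameter tends to zero slowly enough. We use this several times.

For brevity, $\alpha$-generalized Sidon sets are called \textit{admissible}. The \textit{weight} of a set $A$ is $\lambda^{|A|}$, and the weight of a family is the sum of the weights of its members. Let $Z(U)$ be the weight of the family of admissible subsets of $U$. Clearly $Z(U\cup V)\le Z(U)Z(V)$. We call $U$ \textit{negligible} if $\log Z(U)=o(M)$. Since $\log Z(U)\le\lambda|U|$, every set of size $o(N)$ is negligible. For a graph $G$, let $i(G,\lambda)$ be the sum of $\lambda^{|I|}$ over its independent sets $I$.

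\subsection{Isometries and partitions}
An \textit{isometry} of $\Z$ is a translation $x\mapsto x+p$ or a reflection $x\mapsto p-x$. Two different isometries agree at no more than one point. For a finite set $C\subseteq\Z$, write $C_g=\{x\in C: gx\in C\}$. A \textit{solution} in $C$ is a tuple $(a,b,c,d)\in C^4$ with $a+b=c+d$, and $E(C)$ denotes the number of solutions. Summing over all isometries, we have
\begin{equation}\label{energy}
\sum_g|C_g|^2=2E(C).
\end{equation}
For a set $\Gamma$ of isometries that is closed under inverses, let $G_\Gamma$ be the graph on $\Z$ that joins $x$ to $gx$ whenever $g\in\Gamma$ and $gx\ne x$.

\begin{lemma}\label{indep}
If $|\Gamma|\le kn^{o(1)}$, then every admissible set becomes independent in $G_\Gamma$ after $o(M/L)$ elements are deleted. Consequently, $Z(U)\le e^{o(M)}\,i(G_\Gamma[U],\lambda)$ for all $U\subseteq[2n]$.
\end{lemma}
\begin{proof}
Let $A$ be admissible, and let $e_g$ count the $x\in A$ with $gx\in A\setminus\{x\}$. Let $x\neq y$ be two such elements. If $g$ is a translation, then $(x,gy,y,gx)$ is a Sidon 4-tuple. If $g$ is a reflection and $y\ne gx$, then $(x,gx,y,gy)$ is one. Hence $\sum_g\max(e_g-2,0)^2\le2\alpha$, and
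\[
\sum_{g\in\Gamma}e_g\le2|\Gamma|+\sqrt{2\alpha|\Gamma|}=o(M/L)
\]
by \eqref{par}. Delete all the elements counted in this sum. When $A\subseteq[2n]$, there are $e^{o(M)}$ possibilities for the deleted set, each of weight at most 1.
\end{proof}

The next lemma is a covering argument of Vitali type.

\begin{lemma}\label{vitali}
Let $0<\eta<1$. Let $G$ be a finite graph in which the closed neighborhood of each vertex $x$ has size $\omega(x)\le\Delta$. Then $V(G)$ has a partition such that $\omega(x)\le(1+\eta)|Q|$ whenever $x$ lies in the part $Q$, and any two vertices of a part are at distance $O(1+\eta^{-1}\log\Delta)$ in $G$.
\end{lemma}
\begin{proof}
Call $z$ a \textit{peak} if $\omega(x)\le(1+\eta)\omega(z)$ for every neighbor $x$ of $z$. Go through the peaks in order of decreasing $\omega$, and select a peak if its closed neighborhood is disjoint from those of the peaks already selected. Each selected peak $z$ starts a part, consisting of its closed neighborhood.

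Let $x$ be any other vertex. By repeatedly moving to a neighbor at which $\omega$ is larger by a factor exceeding $1+\eta$, we reach a peak $z'$ with $\omega(z')\ge\omega(x)$ in $O(\eta^{-1}\log\Delta)$ steps. Some selected peak $z$ with $\omega(z)\ge\omega(z')$ is within distance 2 of $z'$. Add $x$ to the part of $z$. This part has at least $\omega(z)$ elements, so both conclusions hold.
\end{proof}

\subsection{Three known results}
For a hypergraph $\mathcal H$, let $\Delta_j(\mathcal H)$ be the largest number of edges containing a given $j$-set. We use a special case of the container theorem.

\begin{thm}[\cite{ST}, Corollary 3.6]\label{STthm}
There is $c_0>0$ with the following property. Let $0<\tau\le1/2$, and let $\mathcal H$ be a nonempty 4-uniform hypergraph on $v$ vertices with $\Delta_j(\mathcal H)\le c_0\tau^{j-1}e(\mathcal H)/v$ for $j=2,3,4$. Then there is a family of at most $\exp(c_0^{-1}v\tau\log(1/\tau))$ vertex sets, each spanning at most $e(\mathcal H)/2$ edges, such that every set spanning at most $c_0\tau^4e(\mathcal H)$ edges lies in one of them.
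\end{thm}

We also need the asymptotic form of the robust $3k-4$ theorem of Shao and Xu.

\begin{thm}[\cite{SX}, Theorem 1.1]\label{SXthm}
Let $s\to\infty$, and let $Q_1,Q_2\subseteq\Z$ have $s+o(s)$ elements each. Suppose that some set of size at most $2s+o(s)$ contains $q_1+q_2$ for all but $o(s^2)$ pairs $(q_1,q_2)\in Q_1\times Q_2$. Then $Q_1$ and $Q_2$ differ in $o(s)$ elements from two arithmetic progressions of length $s$ with the same common difference.
\end{thm}

The last tool is Janson's lower tail version of Suen's inequality.

\begin{thm}[\cite{J}, Theorem 10]\label{Suen}
Let $I_1,I_2,\ldots$ be finitely many indicator variables, each a function of some members of a family of independent random variables. For $i\ne j$, write $i\sim j$ if $I_i$ and $I_j$ use a common member. Put $\mu=\sum_i\E I_i$, $\Delta=\sum_{i\sim j}\E I_iI_j$ and $\rho=\max_i\sum_{j\sim i}\E I_j$. Then, for an absolute constant $c_1>0$,
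\[
\mathbb P\Big(\sum_iI_i\le\mu/2\Big)\le\exp\Big(-c_1\min\Big\{\frac{\mu^2}{\mu+\Delta},\frac\mu\rho\Big\}\Big).
\]
\end{thm}

\section{Container lemmas}\label{cont}
As in the work of Morris and Saxton \cite{MS}, we apply the container theorem to a subhypergraph whose degrees are capped.

\begin{lemma}\label{phase}
Fix $j\ge1$, and let $\eta=L^{-j}$ and $f=\eta M/L^3$. For every $V_0\subseteq[n]$ there are at most $e^{o(M)}$ pairs $(C,U)$ of subsets of $V_0$ such that every admissible subset of $V_0$ lies in some $C\cup U$, and each pair satisfies:
\begin{enumerate}
\item $|U|=O(\eta|C|+f)$;
\item there is a family $F$ of $O(|C|^2/f)$ two-element sets such that all but $O(|C|^4n^{-1-\beta/2})$ of the solutions in $C$ with distinct entries contain a member of $F$;
\item $E(C)=O(|C|^2+|C|^3/f)$ and $|C|=O(n/f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Starting from $V_0$, we process a set $V$ of size $v$ as follows. If $v\le2f$, output $(\emptyset,V)$. Otherwise, put $\tau=f/v$ and $e_0=v^4n^{-1-\beta/2}$. By \eqref{par},
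\begin{equation}\label{room}
\tau^3e_0/v=f^3n^{-1-\beta/2}\to\infty\qquad\text{and}\qquad\alpha=o(\tau^4e_0).
\end{equation}
Let $\mathcal H$ be a maximal family of 4-sets $\{a,b,c,d\}\subseteq V$ with $a+b=c+d$, subject to
\[
\Delta_1(\mathcal H)\le e_0/(\eta v),\qquad\Delta_2(\mathcal H)\le c_0\tau e_0/v.
\]
Both caps tend to infinity by \eqref{room}. Also, $\Delta_3(\mathcal H)\le3$.

Suppose that $e(\mathcal H)\ge e_0$. By \eqref{room} and Theorem~\ref{STthm}, each admissible subset of $V$ lies in one of $e^{O(fL)}$ sets $V'\subseteq V$. At least $e_0/2$ edges meet $V\setminus V'$, so $|V'|\le(1-\eta/2)v$. We process each $V'$ in turn. The recursion has depth $O(L/\eta)$, so there are at most $e^{O(fL^2/\eta)}=e^{o(M)}$ outputs.

Suppose that $e(\mathcal H)<e_0$. Let $U$ be the set of vertices, and $F$ the set of pairs, whose degree is at least half of the relevant cap. Then $|U|\le8\eta v$ and $|F|=O(v^2/f)$. Output $(C,U)$, where $C=V\setminus U$. By maximality, a solution in $C$ with distinct entries is an edge of $\mathcal H$ or contains a member of $F$. This proves (i) and (ii). Each pair lies in $O(|C|)$ solutions, so
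\[
\frac{|C|^4}{2n}\le E(C)=O\big(|C|^2+|C|^3/f+|C|^4n^{-1-\beta/2}\big),
\]
which gives (iii).
\end{proof}

We associate three isometries with a solution $(a,b,c,d)$: the translations by $c-a$ and by $d-a$, and the reflection $x\mapsto a+b-x$. The solution is \textit{$\Gamma$-loose} if none of them belongs to $\Gamma$.

\begin{lemma}\label{containers}
There are at most $e^{o(M)}$ triples $(C,U,\Gamma)$, with $C,U\subseteq[n]$, such that every admissible subset of $[n]$ lies in some $C\cup U$, and each triple satisfies:
\begin{enumerate}
\item $|U|=o(N)$, $|C|\le NL^5$ and $E(C)\le kN^2L^{21}$;
\item $\Gamma$ is a set of at most $kL^{55}$ isometries that contains the identity and is closed under inverses;
\item no two members of $\Gamma$ agree at a point of $C$;
\item $C$ contains $o(k^2n)$ solutions that are $\Gamma$-loose.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{phase} to $[n]$ with $j=1$. Since $n/M=N$, the resulting sets $C\cup U$ have size $O(NL^4)$. Apply the lemma to each of them with $j=5$. We obtain pairs $(C,U)$ with
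\[
|C|=O(NL^4),\quad|U|=o(N),\quad|F|=O(kNL^{16}),\quad E(C)=O(kN^2L^{20}).
\]
Let $\Gamma$ consist of the identity and all $g$ with $|C_g|\ge NL^{-17}$. Then (ii) follows from \eqref{energy}.

Two entries of a solution, in specified positions, determine one of its associated isometries $g$, and they have at most $|C_g|$ completions. So the number of loose solutions containing a member of $F$ is $O(|F|NL^{-17})=o(k^2n)$. By Lemma~\ref{phase}(ii), there are $o(k^2n)$ other loose solutions with distinct entries. A loose solution with a repeated entry has $a=b$ or $c=d$. By the Cauchy--Schwarz inequality, there are at most $2\sqrt{|C|E(C)}=o(k^2n)$ of these. This proves (iv).

Finally, move from $C$ to $U$ all points at which two members of $\Gamma$ agree. There are at most $|\Gamma|^2=o(N)$ such points, by \eqref{par}.
\end{proof}

\section{Counting inside a container}\label{count}
Fix a triple $(C,U,\Gamma)$ from Lemma~\ref{containers}. For $X\subseteq C$ and $x\in X$, let
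\[
\omega_X(x)=|\{g\in\Gamma: gx\in X\}|.
\]
By Lemma~\ref{containers}(iii), this is the size of the closed neighborhood of $x$ in $G_\Gamma[X]$. Let $R_X(d)=\{(x,y)\in X^2:x-y=d\}$ and $r_X(d)=|R_X(d)|$.

An integer $d$ is \textit{regular} if the translation by $d$ is not in $\Gamma$. Two members $(x,y)$ and $(x',y')$ of $R_C(d)$ are \textit{linked} if some $g\in\Gamma$ maps $\{x,y\}$ onto $\{x',y'\}$. For regular $d$, let $b(d)$ count the ordered pairs of unlinked members of $R_C(d)$, and put $b(d)=0$ otherwise. Each pair counted by $b(d)$ gives a loose solution $x+y'=x'+y$. Hence
\begin{equation}\label{errors}
\sum_db(d)=o(k^2n),\qquad\sum_{d\text{ not regular}}r_C(d)\le|\Gamma||C|=o(kn).
\end{equation}

We use the probability distribution $\kappa_\ell(d)=\max(\ell-|d|,0)/\ell^2$ on $\Z$. For real numbers $a_x$ supported on $[n]$, it satisfies
\begin{equation}\label{fejer}
\sum_{x,y}a_xa_y\kappa_\ell(x-y)=\sum_{z\in[n+\ell]}\Big(\frac1\ell\sum_{z-\ell<x\le z}a_x\Big)^2\ge\frac{(\sum_xa_x)^2}{n+\ell}.
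\end{equation}
Choose $\theta=o(1)$ so that the two sums in \eqref{errors} are $o(\theta^3k^2n)$ and $o(\theta^2kn)$, respectively. Put $\tilde\omega_X(x)=\omega_X(x)+\theta k$.

\begin{lemma}\label{ETlem}
For every $X\subseteq C$, we have $\sum_{x\in X}\tilde\omega_X(x)^{-1/2}\le(1+o(1))\sqrt n$.
\end{lemma}
\begin{proof}
Let $a_x=\tilde\omega_X(x)^{-1/2}$ on $X$, so that $a_xa_y\le1/(\theta k)$. Let $d$ be regular, and suppose that $(x,y)\in R_X(d)$ is linked to all but $s$ members of $R_X(d)$. Then $\omega_X(x)$ and $\omega_X(y)$ are at least $r_X(d)-s$. If $s\le\theta k$, then $a_xa_y\le1/r_X(d)$, and otherwise $a_xa_y\le s/(\theta k)^2$. Therefore
\[
\sum_{x-y=d}a_xa_y\le1+b(d)/(\theta k)^2.
\]
For $\ell=\theta n$, the choice of $\theta$ now shows that the left side of \eqref{fejer} is at most $1+o(1)$.
\end{proof}

Define
\[
\phi_\lambda(s)=\frac{\log(1+\lambda s)}s=\int_0^\lambda\frac{du}{1+us}.
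\]
This is the contribution of one vertex to $\log i(G,\lambda)$ when $G$ is a clique of size $s$.

\begin{lemma}\label{entropy}
For every $X\subseteq C$, we have $\log Z(X)\le(1+o(1))\sum_{x\in X}\phi_\lambda(\tilde\omega_X(x))+o(M)$.
\end{lemma}
\begin{proof}
Since $\phi_\lambda(s)\le(1+4\theta)\phi_\lambda(s+\theta k)$, it suffices to prove the bound with $\omega_X$ in place of $\tilde\omega_X$. Let $\zeta=\exp(-(\log L)^4)$, let $\Gamma'=\{g:|C_g|\ge\zeta N\}$, and write $G'=G_{\Gamma'}$. By \eqref{energy}, we have $|\Gamma'|\le kn^{o(1)}$. So by Lemma~\ref{indep}, it is enough to bound $\log i(G'[X],\lambda)$.

Put $q=\min(1,\lambda L^6)$ and $\lambda'=\lambda/q\le1$. Let $W$ contain each element of $X$ independently with probability $q$, and let $\Phi=\log i(G'[W],\lambda')$. Then $i(G'[X],\lambda)=\E e^\Phi$. Adding a vertex to $W$ increases $\Phi$ by a number in $[0,\lambda']$. If we expose $W$ one vertex at a time, each martingale difference of $\Phi$ therefore has absolute value at most 1 and conditional variance at most $q(1-q)\lambda'^2$. Using $e^y\le1+y+y^2$ for $|y|\le1$, we obtain
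\begin{equation}\label{mart}
\log\E e^\Phi\le\E\Phi+|X|q(1-q)\lambda'^2\le\E\Phi+|X|\lambda L^{-6}=\E\Phi+o(M).
\end{equation}

We have $q|\Gamma|\le4L^{61}$. By the Chernoff bound, with probability at least $1-n^{-2}$ all closed neighborhoods in $G_\Gamma[W]$ have size at most $L^{62}$. The complementary event contributes $o(1)$ to $\E\Phi$, since $\Phi\le n$. Outside it, apply Lemma~\ref{vitali} to $G_\Gamma[W]$ with $\eta=1/\log L$. Any two vertices of a part are joined in $G_\Gamma[W]$ by a path of length at most $\ell_0=O((\log L)^2)$.

Call $x\in W$ \textit{bad} if a path of length $j\in[1,\ell_0]$ in $G_\Gamma[W]$ joins it to a vertex not adjacent to it in $G'$. Such a path is determined by $x$ and by $g_1,\ldots,g_j\in\Gamma$. The product $g=g_j\cdots g_1$ is not in $\Gamma'$, and $x\in C_g$. So the expected number of bad vertices is at most
\[
\sum_{j\le\ell_0}|\Gamma|^j\cdot\zeta N\cdot q^{j+1}\le qN\zeta\ell_0L^{62\ell_0}=o(qN).
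\]
The other vertices of each part $Q$ form a clique in $G'$. Hence, up to an error of expectation $\lambda'\cdot o(qN)=o(M)$, the variable $\Phi$ is at most
\[
\sum_Q|Q|\,\phi_{\lambda'}(|Q|)\le(1+\eta)\sum_{x\in W}\phi_{\lambda'}(\omega_W(x)).
\]
Given $x\in W$, the variable $\omega_W(x)-1$ is binomial with parameters $\omega_X(x)-1$ and $q$. Thus the conditional mean of $1/\omega_W(x)$ is at most $1/(q\omega_X(x))$. Now $\phi_{\lambda'}(s)$ is an increasing concave function of $1/s$. By Jensen's inequality, the last sum has expectation at most
\[
\sum_{x\in X}q\,\phi_{\lambda'}(q\omega_X(x))=\sum_{x\in X}\phi_\lambda(\omega_X(x)).
\]
Together with \eqref{mart}, this proves the lemma.
\end{proof}

\begin{lemma}\label{core}
We have $Z(C)\le\Lambda e^{o(M)}$. If $Z(C)\ge\Lambda e^{-o(M)}$, then there is $X\subseteq C$ such that $C\setminus X$ is negligible,
\begin{equation}\label{Xprop}
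|X|=(1+o(1))N,\qquad\text{and}\qquad\omega_X(x)\le k+o(k)\ \text{ for all }x\in X.
\end{equation}
\end{lemma}
\begin{proof}
The function $\log(1+s)/\sqrt s$ is strictly increasing on $(0,\xi]$ and strictly decreasing on $[\xi,\infty)$. On the positive integers, its unique maximum is at $s=4$. Let $\psi=\log(1+k\lambda)/\sqrt k$, so that $\psi\sqrt n=\log\Lambda$. In both the dense and the sparse case,
\begin{equation}\label{opt}
\phi_\lambda(\tilde\omega_C(x))\le(1+o(1))\,\psi\,\tilde\omega_C(x)^{-1/2}.
\end{equation}
The first assertion now follows from Lemmas~\ref{ETlem} and \ref{entropy}.

For fixed $\eta>0$, the factor $1+o(1)$ in \eqref{opt} can be replaced by a constant less than 1 whenever $|\omega_C(x)-k|>\eta k$. Suppose that $Z(C)\ge\Lambda e^{-o(M)}$. Let $X=\{x\in C:|\omega_C(x)-k|\le\eta k\}$ and $Y=C\setminus X$, with $\eta\to0$ slowly. The same two lemmas force
\begin{equation}\label{split}
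\sum_{x\in X}\tilde\omega_C(x)^{-1/2}=(1+o(1))\sqrt n,\qquad\sum_{y\in Y}\tilde\omega_C(y)^{-1/2}=o(\sqrt n).
\end{equation}
This gives \eqref{Xprop}.

By Lemma~\ref{ETlem} for $X$ and convexity, the average of $\omega_X$ is at least $k-o(k)$. So $G_\Gamma$ has $o(kN)$ edges between $X$ and $Y$. Let $Y'=\{y\in Y:\tilde\omega_Y(y)<\tilde\omega_C(y)/2\}$. An element of $Y'$ either has at least $k/2$ neighbors in $X$ or satisfies $\tilde\omega_C(y)\le k$. There are $o(N)$ elements of each kind, by the edge count and by \eqref{split}. Since $\phi_\lambda(s)\le\min(\lambda,\sqrt{\lambda/s})$, we get
\[
\sum_{y\in Y}\phi_\lambda(\tilde\omega_Y(y))\le\lambda|Y'|+\sqrt{2\lambda}\sum_{y\in Y}\tilde\omega_C(y)^{-1/2}=o(M).
\]
By Lemma~\ref{entropy}, the set $Y$ is negligible.
\end{proof}

\section{The structure of extremal containers}\label{struct}
For a pattern $S\subseteq\Z_m$ of type $\iota$, let $\widehat S$ be the set of integers in $[km/\iota]$ whose residues lie in $S$. Each cell has exactly $k$ representatives in $\widehat S$. We call this $k$-set the \textit{fiber} of the cell.

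\begin{lemma}\label{structure}
Let $X\subseteq C$ satisfy \eqref{Xprop}. Then there is a pattern $S\subseteq\Z_m$ of type $\iota\in\{1,2\}$, with $m=(1+o(1))\iota n/k$ and with $(1+o(1))M$ cells, such that $|X\setminus\widehat S|=o(N)$.
\end{lemma}

\noindent\textit{Proof.}
Put $r(d)=r_X(d)$ for regular $d$, and $r(d)=0$ otherwise. A member of $R_X(d)$ that is linked to $(x,y)$ is determined by an isometry $g\in\Gamma$ with $x,y\in X_g$. Hence
\begin{equation}\label{square}
r(d)^2\le\sum_{g\in\Gamma}r_{X_g}(d)+b(d).
\end{equation}
For regular $d$, the sum is at most $(k+o(k))r(d)$ by \eqref{Xprop}. Thus, for all $d$,
\begin{equation}\label{rmax}
r(d)\le k+o(k)+\sqrt{b(d)}.
\end{equation}
Fix $0<\delta<1$, and let $d$ be random with distribution $\kappa_\ell$, where $\ell=\delta n$. By \eqref{errors}, uniformly in $u\in\Z$,
\begin{equation}\label{means}
\E\,b(d+u)=o(k^2),\qquad\E\,r(d+u)=\E\,r_X(d+u)+o(k).
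\end{equation}
The first claim is proved in the same way as the equidistribution theorem of Erd\H os and Freud \cite{EF}.

\begin{claim}\label{equi}
Uniformly over intervals $J\subseteq[n]$, we have $|X\cap J|=N|J|/n+o(N)$.
\end{claim}
\begin{proof}
Let $\rho(z)=|X\cap(z-\ell,z]|/\ell$. By \eqref{fejer}, \eqref{rmax} and \eqref{means}, we have $\sum_z\rho(z)^2=\E\,r_X(d)\le k+o(k)$. Therefore
\[
\sum_{z\in[n+\ell]}\Big(\rho(z)-\frac{|X|}{n+\ell}\Big)^2\le\delta k+o(k).
\]
The number $|X\cap J|$ lies between the sums of $\rho$ over two intervals of length $|J|+O(\ell)$. By the Cauchy--Schwarz inequality, it equals $N|J|/n+O(\sqrt\delta N)+o(N)$. This holds for every fixed $\delta$, which proves the claim.
\end{proof}

Write $y_+=\max(y,0)$. We have $\kappa_\ell(d)=T(d/n)/n$, where $T(y)=\delta^{-1}(1-|y|/\delta)_+$ is bounded and Lipschitz. So Claim~\ref{equi} gives, uniformly in $u$,
\begin{equation}\label{tent}
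\E\,r_X(d+u)=k\,\E\big(1-|d+u|/n\big)_++o(k).
\end{equation}
In particular, $\E\,r(d)=k(1-\delta/3)+o(k)$. Put $s_g=|X_g|/N$. By \eqref{Xprop}, we have $\sum_{g\in\Gamma}s_g\le k+o(k)$.

\begin{claim}\label{few}
We have $\sum_{g\in\Gamma}\min(s_g,\delta)\le(2k-1)\delta+o(k)$.
\end{claim}
\begin{proof}
Since $r(d)$ is an integer, $(r(d)-k)(r(d)-k+1)\ge0$. Hence
\begin{equation}\label{low}
\E\,r(d)^2\ge(2k-1)\E\,r(d)-k(k-1)=k^2-\tfrac13k(2k-1)\delta+o(k^2).
\end{equation}
For an upper bound, list $X_g$ as $x_1<x_2<\cdots$. By Claim~\ref{equi}, we have $|x_i-x_j|\ge|i-j|n/N-o(n)$. As $T$ is Lipschitz and decreasing in $|y|$, we get, uniformly in $g$,
\[
\E\,r_{X_g}(d)\le\frac1n\sum_{i,j\le s_gN}\Big(T\Big(\frac{i-j}N\Big)+o(1)\Big)=k\int_0^{s_g}\!\!\int_0^{s_g}T(y-z)\,dy\,dz+o(ks_g).
\]
The integral equals $s_g-\delta/3$ if $s_g\ge\delta$. Otherwise it equals $s_g^2/\delta-s_g^3/(3\delta^2)\le2s_g/3$. Thus
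\begin{equation}\label{riesz}
\E\,r_{X_g}(d)\le ks_g-\tfrac13k\min(s_g,\delta)+o(ks_g).
\end{equation}
Summing over $g$ and using \eqref{square}, we obtain
\[
\E\,r(d)^2\le k^2-\tfrac13k\sum_{g\in\Gamma}\min(s_g,\delta)+o(k^2).
\]
A comparison with \eqref{low} proves the claim.
\end{proof}

From now on, let $\delta\to0$ so slowly that $N=o(\delta n)$, the estimates above remain valid, and the error in Claim~\ref{few} is $o(\delta k)$. Let $\Gamma^*=\{g\in\Gamma:s_g\ge\delta\}$. Then
\begin{equation}\label{star}
|\Gamma^*|\le2k-1+o(k),\qquad\sum_{g\in\Gamma\setminus\Gamma^*}s_g=o(k).
\end{equation}
By Markov's inequality, the following hold with probability $1-o(1)$, for suitable error terms that do not depend on $d$.
\begin{enumerate}[label=(G\arabic*)]
\item $r(d)=k+o(k)$. Indeed, $\E\,r(d)=k-o(k)$, and $\E(r(d)-k)_+=o(k)$ by \eqref{rmax}.
\item All but $o(k^2)$ pairs of members of $R_X(d)$ are linked by an element of $\Gamma^*$. This follows from \eqref{means}, \eqref{riesz} and \eqref{star}.
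\item There are $o(k^3)$ tuples $(x,f,g,h)\in X\times(\Gamma^*)^3$ with $h^{-1}fgx=x-d$. Indeed, there are $O(Nk^3)$ tuples in all, and each of them determines $d$.
\end{enumerate}
Call such a value of $d$ \textit{good}.

Let $d$ be good. Choose $(x,y)\in R_X(d)$ for which only $o(k^2)$ of the tuples in (G3) start with $x$. For each member of $R_X(d)$, choose one isometry mapping $\{x,y\}$ onto it. By (G2), we can make our choices so that all but $o(k)$ of these isometries lie in $\Gamma^*$. Let $P$ be the set of those that do, so $|P|=k+o(k)$.

For all but $o(k^2)$ pairs $(g,h)\in P^2$, there is $f\in\Gamma^*$ such that $h^{-1}fg$ preserves $\{x,y\}$ and does not send $x$ to $y$. This isometry fixes two points, so it is the identity. Therefore
\begin{equation}\label{quot}
hg^{-1}\in\Gamma^*\quad\text{for all but $o(k^2)$ pairs }(g,h)\in P^2.
\end{equation}
We no longer need $P\subseteq\Gamma^*$. Composing every member of $P$ on the right with the reflection that swaps $x$ and $y$ changes neither the images of $\{x,y\}$ nor the quotients $hg^{-1}$. So we may assume that
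\[
P=\{z\mapsto z+p:p\in P_1\}\cup\{z\mapsto p-z:p\in P_2\},\qquad|P_1|\ge|P_2|.
\]
The quotients $hg^{-1}$ are the translations by elements of $(P_1-P_1)\cup(P_2-P_2)$ and the reflections $z\mapsto p-z$ with $p\in P_1+P_2$.

\begin{claim}\label{AP}
There are $\iota\in\{1,2\}$ and $m\ge1$, not depending on the good value $d$, such that the following holds after $o(k)$ elements are changed. The set $P_1$ is an arithmetic progression with difference $m$ and length $k/\iota$. If $\iota=1$, then $P_2=\emptyset$. If $\iota=2$, then $P_2$ is also such a progression, and $P_1+P_2$ lies in a residue class $\sigma$ modulo $m$ that does not depend on $d$.
\end{claim}
\begin{proof}
Let $\Gamma^*$ contain $n_1$ translations and $n_2$ reflections.

In the dense case, $n_1+n_2\le7$, $|P_1|+|P_2|=4$, and \eqref{quot} has no exceptions. We have $n_1\ge|P_1-P_1|\ge2|P_1|-1$. If $P_2=\emptyset$, then equality holds, so $P_1$ is a progression. Otherwise $n_2\ge|P_1+P_2|\ge3$, so $n_1\le4$. This forces $|P_1|=|P_2|=2$ and $P_1-P_1=P_2-P_2$.

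In the sparse case, we use the following observation. If $|Q_1|,|Q_2|=\Theta(k)$, then a set containing $q_1+q_2$ for all but $o(k^2)$ pairs in $Q_1\times Q_2$ has at least $|Q_1|+|Q_2|-o(k)$ elements. To see this, discard $o(k)$ elements so that each remaining one is in $o(k)$ exceptional pairs, and consider $(\min Q_1+Q_2)\cup(Q_1+\max Q_2)$. In particular, $n_1\ge2|P_1|-o(k)$.

If $|P_2|=o(k)$, apply Theorem~\ref{SXthm} to $P_1$ and $-P_1$. If $|P_2|=\Omega(k)$, then $n_2\ge k-o(k)$ by the observation. Now \eqref{star} forces $|P_1|,|P_2|=k/2+o(k)$ and $n_2=k+o(k)$, and we apply Theorem~\ref{SXthm} to $P_1$ and $P_2$. By passing to subsequences, we see that these two cases suffice.

It remains to compare different good values of $d$. By \eqref{quot}, the set $\Gamma^*$ contains all but $o(k)$ of the translations by $jm$ with $|j|<k/\iota$. If $\iota=2$, it also contains all but $o(k)$ of the reflections $z\mapsto p-z$, where $p$ runs through a progression with difference $m$ and length $k-1$. By \eqref{star}, these account for all but at most $1+o(k)$ elements of $\Gamma^*$. Hence $\Gamma^*$ determines $\iota$, $m$ and $\sigma$.
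\end{proof}

\begin{claim}\label{modulus}
We have $m=(1+o(1))\iota n/k$.
\end{claim}
\begin{proof}
Let $u=km/4$ and $k'=(1-\iota/4)k$. For good $d$, Claim~\ref{AP} gives
\begin{equation}\label{overlap}
|P_1\cap(P_1-u)|+|P_2\cap(P_2-u)|=k'+o(k).
\end{equation}
The set $R_X(d+u)$ contains $(x+p+u,\,y+p)$ whenever $p,p+u\in P_1$, and $(p+u-y,\,p-x)$ whenever $p,p+u\in P_2$. These pairs have different second entries, so $r_X(d+u)\ge k'-o(k)$.

We next prove a matching upper bound. By \eqref{quot}, for all but $o(k)$ elements $g\in P$, the set $Pg^{-1}\cap\Gamma$ has $k-o(k)$ members. Each of them maps $gx$ and $gy$ into $X$. By \eqref{Xprop}, only $o(k)$ other members of $\Gamma$ map $gx$ or $gy$ into $X$.

There are at least $k/4-o(k)$ pairs of the first kind above. Write such a pair as $(g_1x,g_2y)$, where $g_1$ and $g_2$ are the translations by $p+u$ and $p$. With $o(k)$ exceptions, the number of members of $R_X(d+u)$ linked to it is at most
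\[
|Pg_1^{-1}\cap Pg_2^{-1}|+o(k)=k'+o(k),
\]
by \eqref{overlap}. With probability $1-o(1)$, the value $d$ is good and $b(d+u)=o(k^2)$, and then $r(d+u)\le k'+o(k)$. Moreover, $\E\,r(d+u)^2=O(k^2)$ by \eqref{rmax} and \eqref{means}. It follows that $\E\,r_X(d+u)=k'+o(k)$. Comparing this with \eqref{tent}, we get $u/n=\iota/4+o(1)$, as required.
\end{proof}

Let $\mathcal G$ be the group generated by $z\mapsto z+m$ and, if $\iota=2$, by $z\mapsto\sigma-z$. By \eqref{quot} and Claim~\ref{AP}, every good $d$ satisfies $\sum_{g\in\mathcal G\cap\Gamma}r_{X_g}(d)\ge k^2-o(k^2)$. Taking expectations and using \eqref{riesz}, we get $\sum_{g\in\mathcal G\cap\Gamma}s_g\ge k-o(k)$. By Lemma~\ref{containers}(iii), at least $(1-o(1))kN$ ordered pairs of elements of $X$ lie in a common orbit of $\mathcal G$.

Discard the elements of $X$ outside $[km/\iota]$ and, if $\iota=2$, those with $2x\equiv\sigma\pmod m$. By Claims~\ref{equi} and \ref{modulus}, we lose $o(N)$ elements. Each orbit meets $[n]$ in $O(k)$ points, so we lose $o(kN)$ pairs. Every remaining orbit meets $[km/\iota]$ in exactly $k$ points. Hence all but $o(N)$ elements of $X$ lie in orbits containing $k-o(k)$ of the remaining elements. There are $(1+o(1))M$ such orbits, and we take their images in $\Z_m$ as the cells of $S$.
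\qed

\section{Proofs of the main theorems}\label{proofs}
A \textit{random lift} of a pattern $S$ is obtained by treating the fibers independently. From each fiber we take nothing with probability $1/(1+k\lambda)$, and otherwise we take a uniformly random element. Each lift contained in $\widehat S$ then has probability proportional to its weight. If $S$ has $(1+o(1))M$ cells, the total weight of these lifts is $\Lambda e^{o(M)}$.

\begin{lemma}\label{defects}
Let $S$ be a pattern with $(1+o(1))M$ cells whose random lift is admissible with probability at least $e^{-o(M)}$. Then we can delete $o(M)$ cells so that at most $k(K_0\alpha+o(M))$ defects remain, where $K_0$ is an absolute constant.
\end{lemma}
\begin{proof}
Call a defect \textit{proper} if it has at least three different entries. For the moment, identify defects that differ by one of the eight symmetries of the equation $a+b=c+d$. A defect is \textit{realized} if it is the reduction modulo $m$ of a solution in the random lift.

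Write the representatives of a residue $a$ as $a_0+i_am$, with $a_0\in[m]$ and $0\le i_a<k/\iota$. Realizing $(a,b,c,d)$ means choosing representatives for which $i_a+i_b-i_c-i_d$ has a prescribed value in $\{-1,0,1\}$. Since $k/\iota\ge2$, a proper defect is realized with probability $\Theta(1/k)$. Two different proper defects are both realized with probability $O(1/k^2)$. Indeed, either they use different elements of one cell, and the probability is zero, or they impose two linearly independent equations.

Fix $\eta>0$, and let $D=k(1+K_1\alpha/(\eta M))$, where $K_1$ is a large absolute constant. Let $\mathcal D$ be a maximal family of proper defects in which every cell is used by at most $D$ members. Suppose that $|\mathcal D|\ge\eta MD$, and apply Theorem~\ref{Suen} to the events that the members of $\mathcal D$ are realized. We have
\[
\mu=\Theta(|\mathcal D|/k)\ge2\alpha,\qquad\rho=O(D/k),\qquad\Delta=O(\mu D/k).
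\]
So the random lift is admissible with probability at most $e^{-\Omega(\mu k/D)}\le e^{-\Omega(\eta M)}$, a contradiction.

Thus $|\mathcal D|<\eta MD=k(\eta M+K_1\alpha)$. Delete the at most $8\eta M$ cells that are used by at least $D/2$ members of $\mathcal D$. By maximality, every remaining proper defect belongs to $\mathcal D$. Letting $\eta\to0$ slowly, we obtain the required bound for proper defects, with $K_0=8K_1$.

The other defects have the form $(a,a,a+m/2,a+m/2)$. Take a maximal family of them in which no two share a cell, and let $z$ be its size. Any two members give a proper defect $(a,\,a'+m/2,\,a+m/2,\,a')$. By \eqref{par} there are $o(M^2)$ proper defects, so $z=o(M)$. Deleting the $2z$ cells involved removes all defects that are not proper.
\end{proof}

\begin{lemma}\label{main}
We have $Z([n])\le\Lambda e^{o(M)}$. Moreover, let $\mathcal F$ be a family of admissible subsets of $[n]$ with weight at least $\Lambda e^{-o(M)}$. Then some $A\in\mathcal F$ has $\big(\frac{k\lambda}{1+k\lambda}+o(1)\big)M$ elements, all but $o(M)$ of which form a lift of a pattern of type $\iota$ with $m=(1+o(1))\iota n/k$, with $(1+o(1))M$ cells, and with at most $k(K_0\alpha+o(M))$ defects.
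\end{lemma}
\begin{proof}
The first assertion follows from Lemmas~\ref{containers} and \ref{core}. For the second, Lemma~\ref{containers} gives a triple $(C,U,\Gamma)$ such that the family $\mathcal F'$ of members of $\mathcal F$ contained in $C\cup U$ has weight at least $\Lambda e^{-o(M)}$. Since $U$ is negligible, $Z(C)\ge\Lambda e^{-o(M)}$. Lemmas~\ref{core} and \ref{structure} give a pattern $S$, with the required modulus and number of cells, such that $U^*=(C\cup U)\setminus\widehat S$ is negligible. In particular, $Z(\widehat S)\ge\Lambda e^{-o(M)}$.

Apply Lemma~\ref{indep} to the $O(k)$ members of $\mathcal G$ that map some point of $[km/\iota]$ into $[km/\iota]$. It shows that every admissible subset of $\widehat S$ becomes a lift after $o(M/L)$ elements are deleted. So the admissible lifts in $\widehat S$ have weight at least $\Lambda e^{-o(M)}$, and Lemma~\ref{defects} applies. We delete the cells given by that lemma. Their fibers contain $o(N)$ points, so $U^*$ remains negligible.

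Every $A\in\mathcal F'$ is the disjoint union of $A\cap U^*$, a set of size $o(M/L)$, and a lift $A'\subseteq\widehat S$. Fix $\eta>0$. By splitting sets into two parts in all possible ways, we see that the sum of $(2\lambda)^{|B|}$ over admissible $B\subseteq U^*$ is at most $Z(U^*)^2=e^{o(M)}$. So the sets $A$ with $|A\cap U^*|>\eta M$ have weight at most $2^{-\eta M}\Lambda e^{o(M)}$. By the Chernoff bound, those with $\big||A'|-\frac{k\lambda}{1+k\lambda}M\big|>\eta M$ have weight at most $\Lambda e^{-\Omega(M)}$. Hence some member of $\mathcal F'$ is of neither kind. Now let $\eta\to0$ slowly.
\end{proof}

For the lower bounds, let $p$ be the largest prime with $k(p^2+p+1)\le n$, so that $p=(1+o(1))M$. Singer \cite{Si} constructed a Sidon set $S_0\subseteq\Z_{p^2+p+1}$ of size $p+1$. As in \cite{ST2}, all its lifts contained in $\widehat{S_0}$ are Sidon sets in $[n]$.

\medskip
\noindent\textit{Proof of Theorem~\ref{dense}.}
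Here the weight of a family is its size, and $M=\sqrt n/2$. The lifts of $S_0$ show that there are at least $5^{p+1}=\Lambda e^{-o(M)}$ admissible sets. Suppose that no constant $c$ works. Then, along some sequence of values of $n$, the family $\mathcal F$ of exceptional sets has size at least $\Lambda e^{-o(M)}$.

Take the set $A\in\mathcal F$ and the pattern $S$ given by Lemma~\ref{main}. Deleting $o(M)$ further cells leaves at most $4K_0\alpha$ defects. We have $|A|=(2/5+o(1))\sqrt n$, $m=(1+o(1))\iota n/4$ and $|S|=(1+o(1))\iota M=(1+o(1))\sqrt{\iota m}$. With $K=4K_0$, the set $A$ is not exceptional, a contradiction.
\qed

\medskip
\noindent\textit{Proof of Theorem~\ref{sparse}.}
Here $k\lambda=\xi$ and $t=(1+o(1))\frac\xi{1+\xi}M$. By Stirling's formula, the lifts of $S_0$ of size $t$ in $\widehat{S_0}$ have weight $\binom{p+1}t\xi^t=\Lambda e^{o(M)}$. Together with Lemma~\ref{main}, this shows that the number of admissible $t$-sets is $\Lambda\lambda^{-t}e^{o(t)}$. By the definitions of $\xi$ and $k$,
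\[
\log\Lambda=(1+o(1))\,t\,\frac{1+\xi}\xi\log(1+\xi)=(2+o(1))t,\qquad\frac1\lambda=(1+o(1))\frac{\xi}{(1+\xi)^2}\cdot\frac n{t^2}.
\]
This proves (i).

If (ii) fails, then along some sequence of values of $n$ the exceptional sets have weight at least $\Lambda e^{-o(M)}$. We have $n/k=(1+o(1))(1+1/\xi)^2t^2$, and $k\le n/t^2$ for large $n$. So Lemma~\ref{main} gives an exceptional set that satisfies the conclusion of (ii), a contradiction.
\qed

\section{Concluding remarks}\label{remarks}
\noindent\textbf{Remark 1.}
We do not know whether type 2 actually occurs in Theorem~\ref{dense}. Suppose that there is a pattern of type 2 without defects, with $2m=(1-o(1))n\le n$ and $|S|=(1+o(1))\sqrt{2m}$. Its lifts in $[2m]$ would be $5^{|S|/2}=5^{(1/2+o(1))\sqrt n}$ Sidon sets. Up to a factor $e^{o(\sqrt n)}$, this is as many as the construction of Saxton and Thomason gives. So excluding type 2 requires either a much finer count or a proof that such patterns do not exist.

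\medskip
\noindent\textbf{Remark 2.}
Our theorems do not describe the pattern $S$ itself. Eberhard and Manners \cite{EM} conjecture that asymptotically extremal Sidon sets in finite abelian groups come from projective planes. By Theorem~\ref{dense}, a classification of these sets in cyclic groups, and of their symmetric analogues, would describe almost all Sidon sets of integers up to $o(\sqrt n)$ elements.

\medskip
\noindent\textbf{Remark 3.}
The number of Sidon sets of size $t$ is $\binom nte^{-o(t)}$ for $t=o(n^{1/3})$, and it is $((\gamma+o(1))n/t^2)^t$ for $n^{1/3+\beta}\le t=o(\sqrt n)$. It would be interesting to know how the modulus emerges in the range $t=n^{1/3+o(1)}$, which our results do not cover.

\end{document}
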